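\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newproof{proof}{Proof}

\newcommand{\EH}{\mathfrak E}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bw}{\mathbf w}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{ch}}

\journal{arXiv}

\begin{document}

\begin{frontmatter}

\title{Classification of quasi-finite simple modules for the elliptic Hall algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\EH$ be the elliptic Hall algebra, or quantum toroidal $\mathfrak{gl}_1$, with parameters $q_1q_2q_3=1$, none of which is a root of unity. We classify all simple $\ZZ^2$-graded $\EH$-modules with finite-dimensional homogeneous components. A nontrivial one is either of highest weight type, or comes from one of the three vector representations, or is an exceptional module which occurs only when $q_1$ and $q_2$ are multiplicatively dependent.
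\end{abstract}

\end{frontmatter}

\section{Introduction}
\label{introduction}

The elliptic Hall algebra $\EH$ of I. Burban and O. Schiffmann \cite{bs} appears in many parts of mathematics and physics. It maps onto the spherical double affine Hecke algebras of type $GL_n$ \cite{sv1}, it acts on the $K$-theory of Hilbert schemes of the plane \cite{ft,sv2}, and it is also known as quantum toroidal $\mathfrak{gl}_1$ \cite{miki,fjmm}. It deforms the enveloping algebra of the centrally extended Lie algebra of a quantum torus, and keeps both the $\ZZ^2$-grading and the $SL_2(\ZZ)$-symmetry of the latter.

A basic problem about an algebra graded by a lattice is to find its simple graded modules which are \emph{quasi-finite}, that is, have finite-dimensional components. The hardest ones to find are usually the \emph{cuspidal} ones, for which these dimensions are bounded. O. Mathieu \cite{mathieu} solved the problem for the Virasoro algebra. For vector fields on a torus it was solved by Y. Billig and V. Futorny \cite{bf}, after work of V. Mazorchuk and K. Zhao \cite{mz}. The non-cuspidal modules of the Virasoro-like algebra, a classical limit of $\EH$, were treated in \cite{lt,ls}.

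For $\EH$ itself, the classification results that we know of concern highest weight modules. K. Miki \cite{miki} showed that the quasi-finite ones are parametrized by rational functions, and their theory has been developed much further, see for instance \cite{fjmm,negut}. The vector representations of \cite{ffjmm} have no highest weight in any direction. As far as we are aware, it has not been known what other such modules exist, even for generic parameters.

In this paper we give the complete list, for all central charges and all parameters $q_1,q_2,q_3$ that are not roots of unity (Theorem \ref{main}). The non-cuspidal simple modules are loop versions of highest weight modules, twisted by $SL_2(\ZZ)$. The cuspidal ones have no continuous parameters: up to degree shifts and signs there are at most four nontrivial ones. Three come from the vector representations. The fourth requires a multiplicative relation between $q_1$ and $q_2$. If $q_1=s^a$ and $q_2=s^b$ with $a,b>0$ coprime, the dimension of each of its components is the rational Catalan number $\frac1{a+b}\binom{a+b}{a}$.

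Section \ref{about} describes the algebra, the modules and the method, and Section \ref{basic} collects the basic lemmas. Modules of highest weight type are treated in Section \ref{highest}. Sections \ref{weights} and \ref{fronts}, the technical core, study the weights of cuspidal modules. The classification is stated and proved in Section \ref{final}.

We fix $q_1,q_2,q_3\in\CC^*$, none a root of unity, with $q_1q_2q_3=1$. They generate a group $\Gamma\subseteq\CC^*$ of rank one or two. For $r\ne0$ put
$$\alpha_r=\alpha_{-r}=(q_1^r-1)(q_2^r-1)(q_3^r-1)/r\ne0.$$
For graded modules, ``simple'' means graded simple. A \emph{basis} is a basis of the group $\ZZ^2$. We write $T$, or $T_k$, for the shift $k\mapsto k+1$ of a sequence. A sequence indexed by $\ZZ$ is \emph{exp-polynomial} if a nonzero polynomial in $T$ kills it. It is then uniquely a finite sum of sequences $z^kP_z(k)$ with $P_z$ polynomial, called its \emph{$z$-parts}.

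\section{About the elliptic Hall algebra}
\label{about}

We use the presentation of \cite{bs}, in the form given in \cite[\S1.1]{sv2}. The algebra $\EH$ has generators $u_\bx$ of degree $\bx\in\ZZ^2\setminus\{0\}$, and central generators $\kappa_\bx$ of degree zero with $\kappa_0=1$, $\kappa_{\bx+\by}=\kappa_\bx\kappa_\by$. For primitive $\bx$ put
$$\sum_{k\ge0}\theta_{k\bx}s^k=\exp\Big(\sum_{r\ge1}\alpha_ru_{r\bx}s^r\Big).$$
The relations are, for primitive $\bx$,
\begin{gather}
[u_{l\bx},u_{k\bx}]=\delta_{k+l,0}\,(\kappa_{k\bx}-\kappa_{k\bx}^{-1})/\alpha_k,\label{heis}\\
\alpha_1[u_\by,u_\bx]=\operatorname{sgn}\det(\bx,\by)\;\kappa_{a(\bx,\by)}\,\theta_{\bx+\by}.\label{triangle}
\end{gather}
Relation (\ref{triangle}) is imposed when $0,\bx,\bx+\by$ form a triangle without interior lattice points. Here $a(\bx,\by)=\epsilon\,(\epsilon_\bx\bx+\epsilon_\by\by-\epsilon_{\bx+\by}(\bx+\by))/2$, where $\epsilon_\bx$ is the sign of the first nonzero coordinate of $\bx$, and $\epsilon$ is $\epsilon_\bx$ if $\det(\bx,\by)>0$ and $\epsilon_\by$ otherwise. The definition is symmetric in $q_1,q_2,q_3$.

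Each $\gamma\in SL_2(\ZZ)$ lifts to an automorphism sending $\kappa_\bx$ to $\kappa_{\gamma\bx}$, and $u_\bx$ to $u_{\gamma\bx}$ times a power of $\kappa_{\gamma\bx}$ \cite[\S6]{bs}. Twisting by it allows us to change coordinates in $\ZZ^2$. Each character $\eta:\ZZ^2\to\{\pm1\}$ gives an automorphism which multiplies $\kappa_\bx$ by $\eta(\bx)$, and multiplies $u_\bx$ by $\eta(\bx)$ if $\epsilon_\bx=-1$ and by $1$ otherwise. We call it a \emph{sign twist}. A one-dimensional module killed by all $u_\bx$ is \emph{trivial}.

Put $e_k=u_{(1,k)}$, $f_k=u_{(-1,k)}$, $p_r=\operatorname{sgn}(r)u_{(0,r)}$, $K=\kappa_{(1,0)}$, and
$$\psi^\pm(w)=K^{\pm1}\sum_{n\ge0}\theta_{(0,\pm n)}w^{\mp n},\qquad \sum_{n\in\ZZ}\Psi_nw^{-n}=\psi^+(w)-\psi^-(w).$$
On a module with $\kappa_{(0,1)}=1$ the $p_r$ commute, so the polynomial ring $\Lambda$ in the $p_r$ acts, and
\begin{equation}
\label{drinfeld}
[p_r,e_k]=e_{k+r},\qquad [p_r,f_k]=-f_{k+r},\qquad \alpha_1[f_l,e_k]=\Psi_{k+l}.
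\end{equation}
On a finite-dimensional $\Lambda$-stable space, $\Psi_n$ is exp-polynomial exactly when $\psi^\pm(w)$ are the expansions at $\infty$ and $0$ of one rational function.

We also consider modules $V=\oplus_iV_i$ graded by the first coordinate only, and call $i$ the \emph{level}. The \emph{loop module} $LV=V\otimes\CC[s^{\pm1}]$, on which $u_{(i,j)}$ acts as $u_{(i,j)}\otimes s^j$, is $\ZZ^2$-graded. Two families will be needed.

First, let $\psi(w)$ be a nonconstant rational function, regular at $0$ and $\infty$, with $\psi(0)\psi(\infty)=1$. Let $V(\psi)$ be the simple $\ZZ$-graded module with $\kappa_{(0,1)}=1$, generated by a vector $v$ which is killed by all $e_k$ and on which $\psi^\pm(w)$ act by the expansions of $\psi$. Let $M(\psi)$ be the simple quotient of $\EH(v\otimes1)\subseteq LV(\psi)$.

Second, call a group $G$ \emph{admissible} if, for some numbering of the parameters, either $G=\langle q_1\rangle$, or $G=\Gamma$ and $q_1^b=q_2^a$ for some $a,b>0$. So the admissible groups are the $\langle q_i\rangle$, together with $\Gamma$ if it has rank one. An \emph{ideal} of $G$ is a nonempty proper subset $I$ stable under $q_1^{-1}$, and in the second case also under $q_2^{-1}$. (When both cases apply, they give the same ideals.) It is determined by the set $q_1I\setminus I=\{x_1,\dots,x_n\}$, where $n=[G:\langle q_1\rangle]$. Let $\tau_i$ be the substitution $x_i\mapsto q_1x_i$. On the space $V(G)$ of finitely supported functions on the set of ideals, let $\kappa_\bx=1$ and
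\begin{equation}
\label{macdonald}
\begin{gathered}
p_r=\frac{\sum_ix_i^r}{q_1^r-1},\qquad
e_k=\sum_i\Big(\frac{x_i}{q_1}\Big)^k\prod_{j\ne i}\frac{x_i-q_2^{-1}x_j}{x_i-x_j}\,\tau_i^{-1},\\
f_k=\frac{q_1}{(q_1-1)^2}\sum_ix_i^k\prod_{j\ne i}\frac{x_i-q_2x_j}{x_i-x_j}\,\tau_i .
\end{gathered}
\end{equation}
The level of $I$ is $|I\setminus I_0|-|I_0\setminus I|$ for a fixed ideal $I_0$. The modules $V(\langle q_i\rangle)$ are the vector representations of \cite{ffjmm}. The module $V(\Gamma)$ is a spherical $GL_n$ version of I. Cherednik's perfect representations \cite{cherednik}; compare \cite{beg} for the rational case. We claim no novelty for these constructions. Our point is that there is nothing else.

Let us explain the argument for a cuspidal module. The eigenvalues of $\psi^\pm(w)$ are rational functions, and each pole forces a further eigenvalue, much as in the Frenkel--Mukhin algorithm \cite{fm}. We show that following the poles produces a periodic pattern, a \emph{front}, which travels off to infinity. A cuspidal module has no room for two fronts. From this we deduce that the module is periodic in one direction of $\ZZ^2$, and therefore, by the $SL_2(\ZZ)$-symmetry, in all directions. Comparing the periods in different directions shows that the front has no multiplicities, and this determines the module.

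\section{Definitions and basic results}
\label{basic}

Write $\doteq$ for equality up to a nonzero constant and a factor $\kappa_\bw$. For a basis $(\bz,\bx)$ and $k\ge1$, relation (\ref{triangle}) gives
\begin{equation}
\label{two}
[u_{k\bz},u_\bx]\doteq u_{k\bz+\bx},\qquad [u_{k\bz-\bx},u_\bx]\doteq\theta_{k\bz}.
\end{equation}
Let $\EH^+$, $\EH^-$, $\EH^0$ be the subalgebras generated by the $\kappa_\bx$ and, respectively, the $e_k$, the $f_k$, the $p_r$.

\begin{lemma}
\label{generation}
(1) If a vector is killed by $u_\bx$ and $u_\by$ for a basis $(\bx,\by)$, then it is killed by $u_{a\bx+b\by}$ for all $a,b>0$.

(2) The $e_k,f_k,\kappa_\bx$ generate $\EH$, and $\EH=\EH^-\EH^0\EH^+=\EH^+\EH^0\EH^-$.
\end{lemma}

\begin{proof}
A primitive $\bz$ in the open cone of $(\bx,\by)$ is the sum of a basis $(\bx',\by')$ lying in the closed cone. By induction $u_\bz$ is, up to a unit, an iterated commutator of $u_\bx$ and $u_\by$. So is $\theta_{k\bz}\doteq[u_{k\bz-\by'},u_{\by'}]$. Since $u_{k\bz}$ is a polynomial without constant term in the $\theta_{l\bz}$, $l\ge1$, we get (1).

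Applying this to the bases $(1,k),(1,k+1)$, and using (\ref{two}) with $\bx=(1,k+1)$ for the multiples of $(1,k)$, we see that $u_{(i,j)}\in\EH^+$ for $i>0$. Likewise $u_{(i,j)}\in\EH^-$ for $i<0$. The commutation relations between $e_k,f_l,p_r$ now give (2).
\end{proof}

\begin{lemma}
\label{exchange}
Let $g(z,w)=\prod_i(z-q_iw)$. Then
$$g(T_k,T_l)e_ke_l+g(T_l,T_k)e_le_k=0,\qquad g(T_l,T_k)f_kf_l+g(T_k,T_l)f_lf_k=0.$$
\end{lemma}

\begin{proof}
These relations are well known; we check that they hold for all our parameters. By (\ref{triangle}),
$$[e_{k+2},e_k]=\frac{\alpha_2}{\alpha_1}u_{(2,2k+2)}+\frac{\alpha_1}2e_{k+1}^2,\qquad [p_1,u_{(2,2k+2)}]=[e_{k+2},e_{k+1}].$$
Put $\sigma=\sum q_i$ and $\sigma'=\sum q_i^{-1}$, so that $\alpha_1=\sigma-\sigma'$ and $\alpha_2/\alpha_1=1+(\sigma+\sigma')/2$. Applying $\operatorname{ad}p_1$ to the first equation gives $[e_{k+3},e_k]=\sigma e_{k+2}e_{k+1}-\sigma'e_{k+1}e_{k+2}$. This is the case $l=k$. Applying $\operatorname{ad}p_r$ to it, $r>0$, gives the case $l=k+r$. The lift of $-1\in SL_2(\ZZ)$ with $e_k\mapsto\kappa_{(-1,-k)}f_{-k}$ gives the second relation.
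\end{proof}

\begin{lemma}
\label{bernstein}
Let $\bx$ be primitive. If the $u_{k\bx}$ act with degrees $k$ on a nonzero $\ZZ$-graded space whose components have bounded dimension, and $\kappa_\bx$ acts by a scalar, then $\kappa_\bx^2=1$.
\end{lemma}

\begin{proof}
Otherwise $[u_{-k\bx},u_{k\bx}]\ne0$ for $k=1$ and for one of $k=2,3$. The second Weyl algebra then has a nonzero module of at most linear growth, contrary to Bernstein's inequality.
\end{proof}

\begin{lemma}
\label{existence}
(1) The module $V(\psi)$ exists and has finite-dimensional levels.

(2) Formulas (\ref{macdonald}) make $V(G)$ a simple module whose levels have bounded dimension.
\end{lemma}

\begin{proof}
Both modules are obtained by specialization from the ring $R$ generated by indeterminates $q_1^{\pm1},q_2^{\pm1}$ and all $\alpha_r^{-1}$. Lemma \ref{generation} holds over $R$.

(1) This is Miki's result \cite{miki}; we give the argument to cover all parameters. Over the fraction field of $R$ the triangular decomposition is a tensor product decomposition \cite[\S1.1]{sv2}. Hence the universal Verma module has an $R$-form with top level $R[K^{\pm1},p_r]$. Specialize it and take the simple quotient $V$.

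Suppose that $V_{-n}$ is finite-dimensional, and that $f_k|V_{-n+1}$ and $\Psi_k|V_{-n}$ are exp-polynomial. By (\ref{drinfeld}) one nonzero polynomial in $T_k$ kills $e_lf_k|V_{-n}$ for all $l$. By simplicity it kills $f_k|V_{-n}$, so $V_{-n-1}$ is finite-dimensional. Moreover (\ref{drinfeld}) gives
\begin{equation}
\label{psif}
\psi^\pm(w)f_k=\prod_i\frac{w-q_iT_k}{w-q_i^{-1}T_k}\,f_k\,\psi^\pm(w),
\end{equation}
expanded in $w^{\mp1}$. So $\Psi_k|V_{-n-1}$ is exp-polynomial, and the induction continues.

(2) For indeterminate parameters, (\ref{macdonald}) defines an action on symmetric Laurent polynomials in $x_1,\dots,x_n$. Up to a rotation of $\ZZ^2$ and a rescaling, it is the polynomial representation of the spherical double affine Hecke algebra, pulled back by the homomorphism of \cite[Theorem 3.1]{sv1}; see also \cite[\S\S1.3--1.4]{sv2}. The operators preserve polynomials with coefficients in $R$, so the action specializes.

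At an ideal $I$ the $x_i$ are distinct. The substitution $\tau_i$ adds $x_i$ to $I$, and the result fails to be an ideal exactly when $x_i=q_2x_j$ for some $j$. The substitution $\tau_i^{-1}$ removes $x_i/q_1$, and the result fails to be an ideal exactly when $x_j=q_2x_i$ for some $j$. These are exactly the cases in which the coefficients in (\ref{macdonald}) vanish. So the operators act on functions on ideals. They satisfy the relations, because symmetric polynomials take arbitrary values on finitely many ideals. The $p_r$ separate ideals, and any two ideals are connected by adding and removing single elements, so $V(G)$ is simple.

Finally, let $\nu:G\to\ZZ$ be a homomorphism with $\nu(q_1)>0$. There is a constant $C$ such that every ideal lies between $\{\nu\le b-C\}$ and $\{\nu\le b\}$ for some $b$. This bounds the number of ideals of each level.
\end{proof}

We will use two standard facts about a quasi-finite simple module $M$. Its graded endomorphisms of degree zero, in particular the $\kappa_\bx$, are scalars. Each nonzero $M_\bw$ is a simple module over the subalgebra $\EH_{(0,0)}$ of degree zero, and determines $M$ up to a degree shift.

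\section{Modules of highest weight type}
\label{highest}

In this section $M$ is a nontrivial quasi-finite simple module. We say that $M$ is \emph{singular} if some nonzero homogeneous vector is killed by $u_\bx$ and $u_\by$ for some basis $(\bx,\by)$. The dichotomy below goes back to Mathieu \cite{mathieu}, and the study of supports follows the pattern of \cite{lt,ls,mz}, although we have only the commutators (\ref{two}) at our disposal.

\begin{lemma}
\label{dichotomy}
If $M$ is not singular, then it is cuspidal.
\end{lemma}

\begin{proof}
The basis $(-i,1),(1-i,1)$ embeds $M_{(i,j)}$ in $M_{(0,j+1)}\oplus M_{(1,j+1)}$. The basis $(1,-j),(1,1-j)$ embeds $M_{(i,j)}$ in $M_{(i+1,0)}\oplus M_{(i+1,1)}$. Apply the first embedding and then the second.
\end{proof}

For primitive $\bz$, call a vector $v$ \emph{$\bz$-smooth} if, for each $\bx$ with $|\det(\bx,\bz)|\le1$, we have $u_{\bx+k\bz}v=0$ for $k\gg0$.

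\begin{lemma}
\label{smooth}
If some nonzero homogeneous vector is $\bz$-smooth, then all vectors are, and $u_{-\bz}$ is injective on $M$.
\end{lemma}

\begin{proof}
We may take $\bz=(0,1)$. Suppose $e_kv=f_kv=p_kv=0$ for $k\ge k_0>0$. By (\ref{two}), $\theta_{(0,n)}v=0$ for $n\ge2k_0$. Hence $p_k$ and $f_k$ kill $e_lv$ for $k\gg0$. By Lemma \ref{exchange}, for $k\ge k_0$ the vector $e_{k+3}e_lv$ is a combination of the $e_{k+3-j}e_{l+j}v$ with $j=1,2,3$, and it is zero if also $l\ge k_0$. Backward induction on $l$ shows that $e_ke_lv=0$ for $k\gg0$. Thus $e_lv$ is smooth, and similarly so is $f_lv$. By simplicity all vectors are smooth.

If $p_{-1}v=0$ for a homogeneous $v\ne0$, then $e_{k-1}\doteq[p_{-1},e_k]$ and $f_{k-1}\doteq[p_{-1},f_k]$ show that all $e_k$ and $f_k$ kill $v$. Then $M$ is trivial, which we excluded.
\end{proof}

\begin{lemma}
\label{halfplane}
If $M$ is singular, then after a change of coordinates and a shift, $M_{(i,j)}=0$ for $i>0$. Moreover $u_\bx$ is then injective for every primitive $\bx$ with negative first coordinate, and $M$ is not cuspidal.
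\end{lemma}

\begin{proof}
Let $N=\{\bw~|~M_\bw=0\}$ and $\Sigma=\{\bz~|~N+\bz\subseteq N\}$. The monoid $\Sigma$ contains $\bz$ whenever $u_{-\bz}$ is injective. So if $u_\bx$ and $u_\by$ kill a nonzero homogeneous vector, for a basis $(\bx,\by)$, then by Lemmas \ref{generation} and \ref{smooth} all lattice points of their open cone lie in $\Sigma$.

\emph{Step 1: $N$ is not empty.} Take such a basis and put $\bz=\bx+\by$. For some $k\ge2$ the operator $u_{k\bz}$ kills $M_0$ and $M_\bx$. It commutes with the injective operator $u_{-\bz}$, so it kills $M_{n\bz}$ and $M_{\bx+n\bz}$ for all $n\ge0$. Then $u_{\bx-2\bz}\doteq[u_{k\bz},u_{\bx-(k+2)\bz}]$ kills $M_{(k+2)\bz}$. This operator is injective, because $2\bz-\bx=\bx+2\by$. Hence $(k+2)\bz\in N$.

\emph{Step 2: the closed convex cone $\mathcal C$ spanned by $\Sigma$ is a half-plane.} Let $\bz$ be primitive and interior to $\mathcal C$. As $\Sigma$ generates the group $\ZZ^2$, for each $\bw$ we have $\bw+k\bz\in\Sigma$ for $k\gg0$, and so also $\bw+k\bz\in N$ for $k\gg0$. Thus all vectors are $\bz$-smooth, $u_{-\bz}$ is injective, and $\bz\in\Sigma$. In particular $\mathcal C\ne\mathbb R^2$, since $M\ne0$.

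Next let $(\mathbf a,\mathbf b)$ be a basis with $\mathbf a\in\Sigma$. We claim that $\mathbf b\in\Sigma$ or $-\mathbf b\in\mathcal C$. If $\mathbf b\notin\Sigma$, there is $\bw\notin N$ with $\bw-\mathbf b\in N$. Then $u_{-\mathbf b}$ and $u_{\mathbf a-\mathbf b}$ kill $M_\bw$, so the cone of $(-\mathbf b,\mathbf a-\mathbf b)$ lies in $\mathcal C$. This proves the claim.

Suppose that $\mathcal C$ contains no line, and consider one of its boundary rays. If the ray is irrational, consecutive convergents give a basis with $\mathbf a$ interior to $\mathcal C$ and $\pm\mathbf b\notin\mathcal C$, contrary to the claim. If it is spanned by a primitive $\bz$, choose a basis $(\mathbf a,\bz)$ with $\mathbf a$ interior to $\mathcal C$. The claim gives $\bz\in\Sigma$, and then the basis $(\bz,k\bz-\mathbf a)$ contradicts it for $k\gg0$. So $\mathcal C=\{\ell\ge0\}$ for a nonzero linear form $\ell$, and $c=\sup\{\ell(\bw)~|~M_\bw\ne0\}$ is finite.

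\emph{Step 3: the half-plane is rational.} Otherwise $\ell$ is injective on $\ZZ^2$ with dense image. By the injectivity in Step 2, $\dim M_\bw$ is a nonincreasing function of $\ell(\bw)$. It is therefore a positive constant on some interval $c-\delta<\ell(\bw)<c$. Take a primitive $\bz$ with $0<\ell(\bz)<\delta/10$. Then $u_{2\bz}$ kills $M_\bw$ whenever $\ell(\bw)>c-\delta$. Indeed, this is clear if $\ell(\bw+\bz)\ge c$, and otherwise it follows by induction from $M_\bw=u_{-\bz}M_{\bw+\bz}$. Choose a basis $(\bz,\bx)$ with $-4\ell(\bz)<\ell(\bx)<-2\ell(\bz)$. By (\ref{two}) the injective operator $u_{2\bz+\bx}$ kills $M_\bw$ whenever $\ell(\bw)>c-\delta/2$, a contradiction.

We may now assume that $\ell$ is the first coordinate. Put $\bz=(1,0)$. If $M$ were cuspidal, each row $\oplus_iM_{(i,j)}$ would be finitely generated over $\CC[u_{-\bz}]$, and so killed by $u_{k\bz}$ for $k\gg0$. Then $u_{(-1,1)}\doteq[u_{k\bz},u_{(-1-k,1)}]$ would kill each row, although it is injective.
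\end{proof}

\begin{corollary}
\label{singular}
If $M$ is singular, then up to a change of coordinates, a shift and a sign twist it is isomorphic to some $M(\psi)$.
\end{corollary}

\begin{proof}
By Lemma \ref{halfplane} we may assume that $W=\oplus_jM_{(0,j)}$ is the top nonzero level. By the triangular decomposition, $W$ is a simple graded $\EH^0$-module and determines $M$. Each $M_{(0,j)}$ embeds in $M_{(-1,0)}$ by $f_{-j}$. So by Lemma \ref{bernstein} and a sign twist we may assume $\kappa_{(0,1)}=1$. Then $W$ is a simple graded $\Lambda$-module, hence is $\CC[s^{\pm d}]$ or is one-dimensional.

In the first case the vectors $f_{-md}s^{md}$ all have the same degree, so there is a nontrivial relation $\sum_mc_mf_{-md}s^{md}=0$. Applying $e_l$ gives $\sum_mc_m\Psi_{l-md}s^{md}=0$ for all $l$. So at $s=1$ the series $\psi^\pm(w)$ are expansions of a nonconstant rational function $\psi$, and $M\cong M(\psi)$ up to a shift.

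In the second case $W=\CC v$ and $\Psi_nv=\delta_{n,0}(K-K^{-1})v$. If $K^2=1$, then $M$ is trivial. Suppose $K^2\ne1$. By (\ref{psif}), $\Psi_nf_kv=b_nf_{k+n}v$ for $n>0$, where the $b_n$ are the Taylor coefficients of a rational function. For $l,m>0$ we get
$$-\alpha_1\,e_lf_mf_{-m}v=\big(b_{l+m}+\delta_{l,m}(K-K^{-1})\big)f_lv.$$
The matrix $(b_{l+m})$ has finite rank and $f_lv\ne0$. So the vectors $f_mf_{-m}v$, all of one degree, span an infinite-dimensional space. This is impossible.
\end{proof}

\section{Weights of cuspidal modules}
\label{weights}

In this section and the next, $\KK\supseteq\CC$ is an algebraically closed field and $M$ is a graded module over $\KK\otimes\EH$, not necessarily simple, with all $\kappa_\bx=1$ and $\dim M_{(i,j)}\le D$. Put
$$M_i=\bigoplus_jM_{(i,j)},\qquad \widehat M_i=\prod_jM_{(i,j)},\qquad \widehat M=\bigoplus_i\widehat M_i.$$
A \emph{weight subspace} is a nonzero finite-dimensional $\Lambda$-stable subspace of some $\widehat M_i$ on which $\Lambda$ has a single eigenvalue $\chi$, its \emph{weight}. We write $\chi=0$ if all $\chi(p_r)$ vanish. Multiplying the $j$-th components by $c^{-j}$, with $c\in\KK^*$, multiplies $\chi(p_r)$ by $c^r$. We call this \emph{scaling}, and \emph{orbits} of weights refer to it. For $a\ne0$, a vector in the kernel of $p_r-a$, $r>0$, is determined in degrees $\ge j$ by its components of degrees $j,\dots,j+r-1$. So this kernel in $\widehat M_i$ has dimension at most $rD$.

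A \emph{divisor} is a finitely supported function $\pi:\KK^*\to\ZZ$, its degree is $\sum_z\pi(z)$, and $[z]$ is the indicator function of $z$. The group $\KK^*$ acts on functions by $(c\pi)(z)=\pi(z/c)$. Put
$$\partial=(q_1-1)(q_2-1)(q_3-1),\qquad (\partial\Delta)(z)=\sum_i\Delta(z/q_i)-\sum_i\Delta(zq_i),$$
where the product is taken in the group ring. A divisor is \emph{exact} if it equals $\partial\Delta$ for a divisor $\Delta$. Such a $\Delta$ is unique, as the $q_i$ have infinite order.

\begin{lemma}
\label{rational}
(1) On a weight subspace of weight $\chi\ne0$ the sequences $e_k$, $f_k$, $\Psi_k$ are exp-polynomial. In particular there is a divisor $\pi$ of degree zero such that $\chi(\psi^\pm(w))$ are the expansions of $\prod_z(1-z/w)^{-\pi(z)}$, that is,
$$r\alpha_r\,\chi(p_r)=\sum_z\pi(z)z^r\qquad(r\ne0).$$

(2) If some $e_k$ is nonzero on $M$, then there is a nonzero weight.
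\end{lemma}

\begin{proof}
Let $r>0$. The part of $M_{(i,j)}$ on which $p_rp_{-r}$ is invertible is mapped isomorphically by $p_r$ onto the same part of $M_{(i,j+r)}$. Hence there is a nonzero polynomial $R_i$ of degree at most $(r+1)D$ with $R_i(p_rp_{-r})M_i=0$. By (\ref{drinfeld}) the sequences $e_k|M_i$ and $f_k|M_i$ are killed, respectively, by
\begin{equation}
\label{killers}
R_{i+1}\big((p_r+T^r)(p_{-r}+T^{-r})\big),\qquad R_{i-1}\big((p_r-T^r)(p_{-r}-T^{-r})\big),
\end{equation}
where $\Lambda$ multiplies on the right. Their product kills $\Psi_k|M_i$. These Laurent polynomials in $T$ remain nonzero under any homomorphism from $\Lambda$ to a field that does not kill $p_r$. Choosing $r$ with $\chi(p_r)\ne0$ or $\chi(p_{-r})\ne0$ (the two cases are symmetric) and taking determinants on the weight subspace, we get (1).

For (2), since $(\operatorname{ad}p_1)^ne_k=e_{k+n}$, the operator $p_1$ is not nilpotent on some $M_i$. Choose a prime ideal of $\Lambda$ containing the annihilator of $M_i$ but not $p_1$. Modulo this prime, $\psi^\pm(w)$ are expansions of one nonconstant rational function, so some $p_{-r}$ with $r>0$ is nonzero. Then $p_1^rp_{-r}$ is not nilpotent on $M_i$, and so has a nonzero eigenvalue. On the corresponding generalized eigenspace $p_1$ is bijective. Hence $\ker(p_1-1)\subseteq\widehat M_i$ is nonzero. It is finite-dimensional, so it contains an eigenvector of $\Lambda$.
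\end{proof}

From now on we identify a weight with its divisor $\pi$, so that $\pi(z)$ is the order of the pole at $z$, and scaling by $c$ sends $\pi$ to $c\pi$.

Let $U$ be a weight subspace of weight $\pi\ne0$. Let $e_{z,k}$, $f_{z,k}$, $\Psi_{z,k}$ be the $z$-parts of the three sequences on $U$. They are analogues of the $\ell$-root operators of \cite{young}. Put
$$E_zU=\sum_ke_{z,k}U,\qquad F_zU=\sum_kf_{z,k}U.$$
These spaces vanish for all but finitely many $z$. By (\ref{drinfeld}), when nonzero they are weight subspaces of weights $\pi+\partial[z]$ and $\pi-\partial[z]$. If no divisor $\pi\pm\partial[y]$ is zero, comparing parts in (\ref{drinfeld}) gives, on $U$,
\begin{equation}
\label{local}
\alpha_1[f_{w,l},e_{z,k}]=\delta_{z,w}\Psi_{z,k+l}.
\end{equation}
If $\pi$ is not exact, then no product of the $E_z$ and $F_z$ leads to the weight zero, so all such products are defined on $U$.

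\begin{lemma}
\label{bounds}
There is a constant $D'$, depending only on $D$, with the following properties. For each eigenvector $v$ of $\Lambda$ of weight $\pi\ne0$, we have $\sum_z|\pi(z)|\le D'$, the sequences $e_kv$ and $f_kv$ satisfy recurrences of order at most $D'$, and no $D'$ consecutive components of $v$ all vanish. The nonzero weights of each level form at most $D'$ orbits.
\end{lemma}

\begin{proof}
If $p_1v\ne0$, then (\ref{killers}) with $r=1$ shows that there are at most $8D$ poles, counted with multiplicity. If $p_1v=0$, take a pole $z$. By (\ref{local}) one of $\pi\pm\partial[z]$ is a weight, and it takes the value $\pm z$ on $p_1$. So in all cases $\sum|\pi(z)|\le n:=16D+6$.

By the Vandermonde determinant, $p_rv\ne0$ and $p_{-r'}v\ne0$ for some $r,r'\in[1,n]$. Now (\ref{killers}) bounds the recurrences, and the vanishing of $n$ consecutive components would force $v=0$. A nonzero component of $v$ is an eigenvector of the degree zero part $\Lambda_0$ of $\Lambda$. So the nonzero weights of a level have at most $nD$ restrictions to $\Lambda_0$. Such a weight is nonzero on generators of both signs, so its restriction to $\Lambda_0$ determines its orbit.
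\end{proof}

\begin{lemma}
\label{rules}
Let $U$ be a weight subspace whose weight $\pi$ is not exact. The following statements hold, also with $E$ and $F$ interchanged.

(1) $F_wE_zU=E_zF_wU$ for $z\ne w$, and $F_zE_zU\subseteq E_zF_zU+U$.

(2) If $F_zU=0$ and $w\notin z\Gamma$, then $F_zF_wU=0$.

(3) If $F_zU=0$, then $E_z^mU\ne0$ for $0\le m\le\pi(z)$.
\end{lemma}

\begin{proof}
Part (1) follows from (\ref{local}). For (2), take the $z^kw^l$-part of Lemma \ref{exchange}. It gives $g(T_l,T_k)f_{z,k}f_{w,l}=0$ on $U$, and $g(T_l,T_k)$ is invertible on such sequences because $g(w,z)\ne0$.

For (3) we may assume $U=\KK v$. Suppose that $W=E_z^mU\ne0$ and $E_zW=0$. We must show $\pi(z)\le m$. By (\ref{local}), the vector $f_{z,l}e_{z,k_1}\cdots e_{z,k_m}v$ is a sum of $m$ terms, of which the $i$-th depends on $l$ and $k_i$ only through $l+k_i$. It is therefore killed by the $m$-th order difference $\prod_i(T_l-T_{k_i})$. On the vectors $e_{z,k_1}\cdots e_{z,k_m}v$ the operator $p_r$ acts as a constant plus $\sum_iT_{k_i}^r$. So every symmetric polynomial in the $T_{k_i}$ is realized by an element of $\Lambda$. We obtain $\lambda_0,\dots,\lambda_m\in\Lambda$, with $\lambda_m=1$, such that $\sum_af_{z,l+a}\lambda_a=0$ on $W$.

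Since $E_zW=0$, (\ref{local}) now gives $\sum_a\Psi_{z,n+a}\lambda_a=0$ on $W$ for all $n$. Applied to an eigenvector, this says that the weight of $W$ has a pole of order at most $m$ at $z$. That order is $\pi(z)$, because $\partial[z]$ vanishes at $z$.
\end{proof}

We shall need limits of weights. Let $v_k\in\widehat M_{i_k}$, $k\ge0$, be eigenvectors of nonzero weights $\pi_k$. Fix a nonprincipal ultrafilter $\omega$ on the indices, and let $\KK^\omega$ be the ultrapower of $\KK$. The ultraproducts $M^\omega_{(i,j)}=\prod_\omega M_{(i+i_k,j)}$ form a module over $\KK^\omega\otimes\EH$ with the same bound $D$. By Lemma \ref{bounds} the $v_k$ define a nonzero eigenvector $v^\omega$, whose weight is the divisor $\pi^\omega$ defined by the $\pi_k$. If $F_{z_k}$ kills $v_k$ for all $k$, then $F_z$ kills $v^\omega$ for $z=(z_k)$. Indeed, the minimal polynomial of $l\mapsto f_lv_k$ has bounded degree and does not vanish at $z_k$. The same holds for $E$.

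\section{Moving fronts}
\label{fronts}

Let $\nu:\KK^*\to\mathbb R$ be a homomorphism which is integer-valued on $\Gamma$, with $\nu(q_1),\nu(q_2)>0$, and put $H=-\nu(q_3)=\nu(q_1)+\nu(q_2)$. If $\Gamma$ has rank one, we number the parameters so that this is possible. If $\Gamma$ has rank two, we allow every numbering and take $\nu(q_1)=\nu(q_2)=1$. The words \emph{high} and \emph{low}, applied to points, refer to $\nu$. The formula for $\partial$ shows the following.

\begin{quote}
$(*)$ If $z$ runs over the lowest points of $\supp\Delta$, then the $zq_3$ are the lowest points of $\supp\partial\Delta$, with values $\Delta(z)$. If $z$ runs over the highest points, then the $z/q_3$ are the highest points of $\supp\partial\Delta$, with values $-\Delta(z)$.
\end{quote}

In particular, on a coset of $\Gamma$, the operator $\partial$ kills no nonzero function whose support is bounded on one side.

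Put $\nabla=(1-q_1)(1-q_2)$. A \emph{front} on a coset $Z$ of $\Gamma$ is a function $\Phi$ on $Z$, with a \emph{background} $B$ and a \emph{period} $c\in\Gamma$, of one of two types.

\begin{itemize}
\item[(I)] $B$ is the indicator of $\{zq_3^k~|~k\in\ZZ\}$, $\Phi$ is the indicator of $\{zq_3^k~|~k\le0\}$, and $c=q_3$.
\item[(II)] $\Gamma$ has rank one, $B:Z\to\ZZ_{\ge0}$ is nonzero, $\nabla B=0$, $cB=B$, $\nu(c)>0$, and $\Phi$ equals $B$ on some set $\{\nu\le b\}$ and is zero elsewhere.
\end{itemize}

In both cases $\partial B=0$, so $\partial\Phi$ is a divisor. Also $c\Phi-\Phi$ is a divisor of some degree $n>0$, which we call the \emph{step}.

Choose a homomorphism $\mu:\KK^*\to\mathbb R$ with finite kernel on $\Gamma$, and put $\ch\pi=\sum_z\pi(z)e^{\mu(z)t}$. Exact divisors have $\ch\pi=O(t^3)$. From $(c-1)\partial\Phi=\partial(c\Phi-\Phi)$ we get
\begin{equation}
\label{moment}
\ch\partial\Phi=\frac{n\beta}{\mu(c)}\,t^2+O(t^3),\qquad \beta=\mu(q_1)\mu(q_2)\mu(q_3)\ne0.
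\end{equation}
So $\partial\Phi$ has degree zero and is not exact.

\begin{lemma}
\label{speed}
If two fronts have periods $c,c'$ and steps $n,n'$, then $c^{n'}c'^{\,n}$ is not a root of unity.
\end{lemma}

\begin{proof}
In rank two this number is some $q_iq_j$. In rank one, $\nu(c)/n=-H$ for type (I), so it suffices to show that $0<\nu(c)/n<H$ for type (II). Let $h=\max(\nu(q_1),\nu(q_2))$. We have $B(z)\le B(z/q_1)+B(z/q_2)$. If $B$ vanished on some set $\{b-h<\nu\le b\}$, it would vanish at all higher points, hence everywhere. So $\nu(c)/n\le h<H$.
\end{proof}

Let $U$ be a weight subspace whose weight $\rho+\partial\Phi$ is not exact. We say that $U$ \emph{carries $\Phi$ forwards} if $F_zU=0$ and $\rho(z)=0$ for all $z\in\supp(B-\Phi)$. It \emph{carries $\Phi$ backwards} if $E_zU=0$ and $\rho(z)=0$ for all $z\in\supp\Phi$.

A front that is carried can be moved. In the forward case, go through the points of $\supp(B-\Phi)$ in order, by increasing $k$ for type (I) and by increasing $\nu$ for type (II), and apply $E_z^{B(z)}$ at the point $z$. When $z$ is reached, the order of the pole there is $1$ for type (I), and $B(z/q_1)+B(z/q_2)-B(zq_3)=B(z)$ for type (II). By Lemma \ref{rules}(1) and (3) the result is never zero. Thus for each $k\ge0$ we obtain a weight subspace of weight $\rho+\partial(c^k\Phi)$, lying $kn$ levels higher and carrying $c^k\Phi$. In the backward case the $F_z$ give the same conclusion for each $k\le0$. By Lemma \ref{rules}(1) and (2), applying $E_w$ or $F_w$ with $w\notin Z$ preserves the property of carrying $\Phi$.

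\begin{lemma}
\label{runaway}
Let $U$ be a weight subspace of weight $\pi$. Let $Z$ be a coset of $\Gamma$ such that $\pi|Z$ is not exact and has nonnegative degree. Then some product of the $E_z$ and $F_z$, $z\in Z$, takes $U$ to a weight subspace carrying a front on $Z$.
\end{lemma}

\begin{proof}
All points below lie in $Z$. Let $S^+$ be the set of points that occur in some nonzero product $E_{z_1}\cdots E_{z_m}U$, and define $S^-$ likewise with $F$. Lemma \ref{rules}(1) allows us to move all $E$'s, or all $F$'s, to the right. Hence, if any product of $E$'s and $F$'s takes $U$ to a nonzero space of weight $\pi+\partial\Delta$, then
\begin{equation}
\label{signs}
\Delta(z)>0\ \Rightarrow\ z\in S^+,\qquad \Delta(z)<0\ \Rightarrow\ z\in S^-.
\end{equation}

\emph{Step 1.} Suppose that $S^+$ is unbounded below. Choose a nonzero product of $E$'s whose lowest point $z$ is lower than $\supp\pi$ and lower than all $w$ with $F_wU\ne0$. By $(*)$ its weight has a pole at $zq_3$. By Lemma \ref{rules} we may apply $E_{zq_3}$, then $E_{zq_3^2}$, and so on, without reaching zero. After enough steps the subspace carries a front of type (I) forwards. In the same way, if $S^-$ is unbounded above, we find a front of type (I) carried backwards.

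So assume that neither happens, for any allowed numbering. In rank two the three functions $\nu$ have sum zero on $\Gamma$, so $S^+$ and $S^-$ are finite. In either rank, $S^+\cap\{\nu<a\}$ is finite for every $a$.

\emph{Step 2.} Let $C$ bound $\nu$ from above on $S^-\cup\supp\pi$, and choose $a>C+H$ outside $\nu(Z)$. Apply operators $E_z$ with $\nu(z)<a$ to $U$ for as long as a nonzero result is possible. The weights so obtained are distinct and are supported in a fixed finite set, so by Lemma \ref{bounds} the process stops. We reach a weight subspace $U'$, of weight $\pi+\partial\Delta$ with $\Delta\ge0$, such that
$$E_zU'=0\ \text{ for }\nu(z)<a,\qquad F_zU'=0\ \text{ for }\nu(z)>a.$$
The second property follows from (\ref{signs}). Let $\pi'$ be the restriction of its weight to $Z$. Then $\pi'\ne0$ and $\deg\pi'\ge0$.

We claim that $\pi'$ is negative at the highest points of its support. If $\supp\Delta$ has a point above $C$, this follows from $(*)$. Otherwise $\nu\le C+H$ on $\supp\pi'$. Suppose that a highest point $w$ is a pole. By $(*)$ and Lemma \ref{rules} we may apply $F_w,F_{w/q_3},\dots$ in turn, up to the first of these points that lies above $C$, since all of them are below $a$. The result is nonzero, which contradicts (\ref{signs}). The claim follows.

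\emph{Step 3.} Define functions $X$, supported on $\{\nu>a\}$, and $Y$, supported on $\{\nu<a\}$, recursively on these sets by
\begin{align*}
X(z)&=\max\{0,\ \pi'(z)+X(z/q_1)+X(z/q_2)-X(zq_3)\},\\
Y(z)&=\max\{0,\ \pi'(z)+Y(zq_1)+Y(zq_2)-Y(z/q_3)\}.
\end{align*}
Apply the $E_z^{X(z)}$ to $U'$ in order of increasing $\nu$. The second entry in the maximum is the order of the pole at $z$ when $z$ is reached. So by Lemma \ref{rules} the result is never zero. The same holds when the $F_z^{Y(z)}$ are applied to $U'$ in order of decreasing $\nu$. Consequently $X,Y\le D'$, $\supp X\subseteq S^+$, and $\supp Y\subseteq S^-\cup\supp\Delta$.

The definitions give $\pi'\le\nabla X+q_3\nabla Y$ everywhere. Suppose that $X$ and $Y$ both have finite support. Then the right side has degree zero, so equality holds. But each of $\nabla X$ and $q_3\nabla Y$, if nonzero, is positive at the highest points of its support. This contradicts Step 2.

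So one of them, say $X$, has infinite support, and $\Gamma$ has rank one. Above $\supp\pi'$ the recursion for $X$ is invariant under $\Gamma$. It depends only on the values in a window of length $H$, for which there are finitely many possibilities. Hence $X$ agrees at all sufficiently high points with a function $B\ne0$ satisfying $cB=B$, for some $c\in\Gamma$ with $\nu(c)>0$. The recursion gives $\nabla B\ge0$. The sum of $\nabla B$ over $Z/\langle c\rangle$ is zero, so $\nabla B=0$. After enough steps the subspace therefore carries a front of type (II) forwards. The case of $Y$ gives one carried backwards.
\end{proof}

A divisor of degree zero that is not exact always has a coset as in Lemma \ref{runaway}, because exact divisors have degree zero.

\begin{lemma}
\label{onefront}
Every weight that is not exact has the form $\partial\Phi+\partial\Delta$, with $\Phi$ a front and $\Delta$ a divisor.
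\end{lemma}

\begin{proof}
By Lemma \ref{runaway} we may assume that the weight is $\rho+\partial\Phi$, and belongs to a subspace carrying $\Phi$. Suppose that $\rho$ is not exact. Move the front by $k$ periods, choose an eigenvector $v_k$ in the resulting subspace, and pass to the limit. The vector $v^\omega$ has weight $\rho+\partial(y\Phi)$ and its span carries $y\Phi$, where $y=(c^{\pm k})_k\notin\KK$. Apply Lemma \ref{runaway} to a coset on which $\rho$ is not exact and has nonnegative degree. We obtain a weight subspace for $M^\omega$ which carries two fronts on different cosets.

Let their periods be $c,c'$, their steps $n,n'$, and their directions $\varepsilon,\varepsilon'=\pm1$. We can move them independently, by any numbers $k,k'\ge0$ of periods. Given $L$, choose $k_0,k_0'$ large and take
$$k=k_0+mn',\qquad k'=k_0'-\varepsilon\varepsilon'mn,\qquad 0\le m\le L.$$
All these weights lie in one level, and the divisors of the moved fronts are disjoint from the fixed remainder. When $m$ increases by one, the ratio of the positions of the two fronts is multiplied by $(c^{n'}c'^{\,n})^\varepsilon$. By Lemma \ref{speed}, more than $L$ numbers occur as ratios of two points in the support of a weight of this level. But these ratios are invariant under scaling, so by Lemma \ref{bounds} there are at most $D'^3$ of them. For large $L$ this is a contradiction.
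\end{proof}

\begin{corollary}
\label{nonexact}
If $e_0,e_1$ have no common kernel on $M$, and neither have $f_0,f_1$, then no nonzero weight is exact.
\end{corollary}

\begin{proof}
Let $\partial\Delta\ne0$ be a weight, and suppose that $\deg\Delta\ge0$. The other case is symmetric. By hypothesis some $E_z$ is nonzero on any weight subspace of nonzero weight. So we obtain nonzero weights $\pi_k=\partial\Delta_k$ with $\deg\Delta_k\to\infty$. If $\pi^\omega$ were exact, then $\deg\Delta_k$ would be constant for almost all $k$. Hence by Lemma \ref{onefront}, $\pi^\omega$ differs by an exact divisor from $y\,\partial\Phi$, where $\Phi$ is a front on $\Gamma$ and $y=(y_k)$. Then $y_k\partial\Phi$ is exact for almost all $k$, contrary to (\ref{moment}).
\end{proof}

\section{Proof of the main result}
\label{final}

We return to $\KK=\CC$. Let $M$ be a nontrivial quasi-finite simple module which is not singular. By Lemma \ref{dichotomy} it is cuspidal. By Lemma \ref{bernstein} and a sign twist we may assume that all $\kappa_\bx=1$. These properties hold in every coordinate system. By Lemmas \ref{rational} and \ref{onefront} and Corollary \ref{nonexact}, there is an eigenvector $v\in\widehat M$ whose weight is congruent to $\partial\Phi$, for some front $\Phi$, modulo exact divisors.

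\begin{lemma}
\label{periodic}
The module $M$ has an automorphism of degree $(0,d)$ for some $d>0$.
\end{lemma}

\begin{proof}
It is enough to show that $\EH v$ has finite-dimensional levels. Indeed, let $v\in\widehat M_i$. Infinitely many components of $v$ are nonzero, so infinitely many of the simple $\EH_{(0,0)}$-modules $M_{(i,j)}$ are quotients of $(\EH v)_i$. Two of them are then isomorphic, and so $M$ is isomorphic to a vertical shift of itself.

Let $W$ be the sum of all weight subspaces with weights congruent to $\partial\Phi$. It is a submodule of $\widehat M$. On each weight subspace $\psi^+(w)$ is rational, and hence so is its logarithmic derivative. Thus for $r\gg0$ we have $r\alpha_rp_r=\sum_zz^rP_z(r)$ there, with polynomials $P_z$ whose coefficients lie in the image of $\Lambda$. Define commuting operators $N_m$ on $W$ by
$$\sum_{m\ge0}N_mt^m=\sum_ze^{\mu(z)t}P_z(t).$$
On a subspace of weight $\pi$ the eigenvalue of this series is $\ch\pi$. The substitution $z^rP(r)\mapsto e^{\mu(z)t}P(t)$ is multiplicative and sends $r\alpha_r$ to $\beta t^3+O(t^4)$. So (\ref{drinfeld}) gives
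$$[N_3,e_k]=\beta e_k,\qquad [N_3,f_k]=-\beta f_k.$$
Therefore $N_3$ acts on each level $(\EH v)_i$ by a scalar $\lambda_i$.

Suppose that $\pi$ and $y\pi$ are both weights of $(\EH v)_i$. Both are congruent to $\partial\Phi$, which is supported on one coset and is not exact, so $y\in\Gamma$. The coefficients of $t^3$ in $\ch\pi$ and in $e^{\mu(y)t}\ch\pi$ agree, so $\mu(y)=0$ by (\ref{moment}). There are finitely many such $y$. By Lemma \ref{bounds}, $(\EH v)_i$ has finitely many weights.

Let $W'\subseteq W_i$ be the generalized eigenspace for one of them, $\pi$. It remains to show that the locally nilpotent operator $N=N_3-\lambda_i$ has finite-dimensional kernel on $W'$. Let $J$ multiply the $j$-th component of a vector by $j$. Since $[J,p_r]=rp_r$, the operator $J$ preserves $W'$, and $[J,N_3]=N_2$. By (\ref{moment}), $N_2$ is invertible on $W'$. Thus $[N_2^{-1}J,N]=1$, and in characteristic zero this makes the locally nilpotent operator $N$ surjective.

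Choose $r>0$ such that the eigenvalue $a$ of $p_r$ on $W'$ is nonzero. Then $\tau=p_r-a$ is locally nilpotent with finite-dimensional kernel, so $W'$ is an Artinian $\CC[[\tau]]$-module. A surjective endomorphism of such a module has finite-dimensional kernel, and $N$ is one.
\end{proof}

\begin{lemma}
\label{cuspidal}
There is an admissible group $G$ such that $LV(G)$ is a finite direct sum of shifts of $M$.
\end{lemma}

\begin{proof}
Let $\mathcal L\subseteq\ZZ^2$ be the group of degrees of homogeneous automorphisms of $M$. By Lemma \ref{periodic}, applied in two coordinate systems, it has rank two. Choose automorphisms $S$ and $S'$ whose degrees $(0,d)$ and $(m,*)$ generate $\mathcal L$, with $d,m>0$. Put
$$V=\{v\in\widehat M~|~Sv=v\},\qquad V_i\cong\bigoplus_{j\bmod d}M_{(i,j)}.$$
By the minimality of $d$, the nonzero summands of $V_i$ are pairwise nonisomorphic simple $\EH_{(0,0)}$-modules. So every $\ZZ$-graded submodule of $V$ comes from a graded submodule of $M$, and $V$ is simple. The same decomposition shows that $LV$ is the direct sum of $d$ shifts of $M$. We prove that $V\cong V(G)$ after replacing $S$ by a scalar multiple, which has the effect of scaling $V$.

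\emph{Step 1: the weights of $V$.} Let $\Omega_i$ be the finite set of weights of $V_i$. Scaling by a $d$-th root of unity $\zeta$ preserves $V$. Since $S$ and $S'$ commute up to a scalar, $S'$ followed by scaling by a suitable $g\in\CC^*$ also preserves $V$. Thus
\begin{equation}
\label{symmetry}
\zeta\Omega_i=\Omega_i,\qquad g\Omega_i=\Omega_{i+m}.
\end{equation}
If $V$ had an eigenvector $v$ of weight zero, the span of the $e_kv$ would contain an eigenvector of some weight $\partial[z]$. So by Corollary \ref{nonexact} no weight of $V$ is exact.

By Lemma \ref{runaway}, some weight subspace of $V$, of weight $\rho+\partial\Phi$, carries a front $\Phi$ with background $B$. If $\rho\ne0$, moving the front gives infinitely many orbits of weights, contrary to (\ref{symmetry}). So $\partial\Phi$ is a weight, say of level zero. As $V$ is simple, each weight of level $i$ is $\partial\Theta$, where $\Theta-\Phi$ is a divisor of degree $i$.

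\emph{Step 2: $B$ is the indicator of a group.} Apply this to the weights $g\,\partial\Phi$ and $\zeta\,\partial\Phi$. Comparing cosets gives $g,\zeta\in\Gamma$. By $(*)$, $g\Phi-\Phi$ is a divisor of degree $m$, and $\zeta\Phi-\Phi$ is a divisor. Hence $g$ has infinite order, and $B$ is invariant under the group $G$ generated by $g$ and the $d$-th roots of unity. Summing $g\Phi-\Phi$ along each orbit of $g$, we obtain
\begin{equation}
\label{count}
m=d\sum_{z\in(\supp B)/G}B(z).
\end{equation}
So $d$ divides $m$ in every coordinate system. There are coordinates in which $\mathcal L=a\ZZ\oplus ab\ZZ$ with $a,b>0$. In them $m=a$ and $d=ab$, so $b=1$. Therefore $\mathcal L=d\ZZ^2$, and $m=d$ in every coordinate system. By (\ref{count}), $B$ is the indicator of one coset of $G$. After scaling, it is the indicator of $G$.

Fix a point $z$. By (\ref{symmetry}), $\Theta(z)=0$ for all weights $\partial\Theta$ of sufficiently negative level, and $\Theta(z)=B(z)$ for all weights of sufficiently positive level. By simplicity and the triangular decomposition, $V=\EH^+V_{\le i}=\EH^-V_{\ge i}$ for every $i$. So $0\le\Theta\le B$ for all weights, and we may regard each $\Theta$ as a subset of $G$. In particular, on a subspace of weight $\partial\Theta$, the operator $E_z$ vanishes for $z\in\Theta$, and $F_z$ vanishes for $z\notin\Theta$.

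\emph{Step 3: $G$ is admissible and $\Phi$ is an ideal of it.} This is clear for type (I). For type (II), the equation $\nabla B=0$ says that $1+q_1q_2=q_1+q_2$ in the group ring of $\Gamma/G$. So $G$ contains $q_1$ or $q_2$. If it contains both, then $G=\Gamma$.

Suppose, say, that $q_1\in G$ and $q_2,q_3\notin G$. Then $(\partial\Theta)(z)=\Theta(z/q_1)-\Theta(zq_1)$ for $z\in G$. By Lemma \ref{rules}(3) we can add to $\Phi$, one after another, all its missing points in $\langle q_1\rangle$. This gives weights of arbitrarily large level. By Step 2 every point of $G$ must eventually be added, so $G=\langle q_1\rangle$. In both cases $\Phi=G\cap\{\nu\le b\}$ is an ideal.

\emph{Step 4: $V\cong V(G)$.} By (\ref{macdonald}) the weights of $V(G)$ are the $\partial I$, for $I$ an ideal. The results of Section \ref{weights} apply to $V(G)$, which embeds in the completion of $LV(G)$. Choose eigenvectors $v\in V$ and $v'\in V(G)$ of weight $\partial\Phi$, shift the levels so that they agree, and put $U=\CC(v,v')\subseteq V\oplus V(G)$.

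The part of $\EH U=\EH^+\EH^-U$ of weight $\partial\Phi$ is a sum of spaces
$$E_{z_1}\cdots E_{z_k}F_{w_1}\cdots F_{w_k}U,$$
where the $w_i$ are distinct points of $\Phi$ and the $z_i$ are a permutation of them. Move $E_{z_k}$ to the right by Lemma \ref{rules}(1). Since $E_{z_k}U=0$, the space is contained in one of the same form with $k-1$ in place of $k$. By induction it is contained in $U$. So $\EH U$ is a proper submodule of $V\oplus V(G)$ which projects onto both simple summands. It is therefore the graph of an isomorphism.
\end{proof}

\begin{theorem}
\label{main}
Let $q_1q_2q_3=1$, where no $q_i$ is a root of unity. Up to degree shifts and sign twists, the quasi-finite simple $\ZZ^2$-graded $\EH$-modules are exactly the following.
\begin{itemize}
\item[(1)] The trivial module.
\item[(2)] The $SL_2(\ZZ)$-twists of the modules $M(\psi)$, where $\psi$ is a nonconstant rational function, regular at $0$ and $\infty$, with $\psi(0)\psi(\infty)=1$.
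\item[(3)] One simple summand $M(G)$ of $LV(G)$ for each group $G$ among $\langle q_1\rangle$, $\langle q_2\rangle$, $\langle q_3\rangle$ and, if $q_1$ and $q_2$ are multiplicatively dependent, $\langle q_1,q_2\rangle$.
\end{itemize}
The modules in (2) are not cuspidal. Those in (3) are cuspidal, and distinct groups $G$ give modules that are not isomorphic up to shift.
\end{theorem}

\begin{proof}
By Corollary \ref{singular} and Lemma \ref{cuspidal}, every quasi-finite simple module is on the list. The modules in (2) are quasi-finite by Lemma \ref{existence}, and are not cuspidal by Lemma \ref{halfplane}.

Let $G$ be admissible, and let $M$ be a simple graded subquotient of the cuspidal module $LV(G)$. The ring $\Lambda_0$ acts on $M$ through restrictions of the weights $\partial I$. So $M$ is not trivial, and by Lemma \ref{halfplane} it is not singular. By Lemma \ref{cuspidal}, some $LV(G')$ is a direct sum of shifts of $M$. Comparing the characters of $\Lambda_0$ gives $\partial I'=y\,\partial I$ for an ideal $I$ of $G$, an ideal $I'$ of $G'$, and some $y\in\CC^*$.

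This forces $G'=G$. Indeed, an ideal differs from a front by a divisor. In rank two the coefficient of $t^2$ in (\ref{moment}) distinguishes the three groups. In rank one its sign distinguishes $\langle q_3\rangle$ from the other groups, and for the other groups $(*)$ gives $I'=yI$, whence $G'=G$. Thus $LV(G)$ is a direct sum of shifts of one simple module $M(G)$, and this module determines $G$.
\end{proof}

If $G$ is torsion-free, then $d=1$ in Lemma \ref{cuspidal}, so $M(G)=LV(G)$. Its components have dimension equal to the number of ideals of $G$ up to translation. This number is $1$ for $G=\langle q_i\rangle$. For $G=\Gamma$ with $q_1=s^a$, $q_2=s^b$ and $a,b>0$ coprime, it is the rational Catalan number $\frac1{a+b}\binom{a+b}{a}$, by Beauville's count \cite[\S4]{beauville}.

\begin{thebibliography}{99}

\bibitem{beauville} A. Beauville, Counting rational curves on K3 surfaces, Duke Math. J. 97 (1999) 99--108.

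\bibitem{beg} Yu. Berest, P. Etingof, V. Ginzburg, Finite-dimensional representations of rational Cherednik algebras, Int. Math. Res. Not. 2003, no. 19, 1053--1088.

\bibitem{bf} Y. Billig, V. Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, J. Reine Angew. Math. 720 (2016) 199--216.

\bibitem{bs} I. Burban, O. Schiffmann, On the Hall algebra of an elliptic curve, I, Duke Math. J. 161 (2012) 1171--1231.

\bibitem{cherednik} I. Cherednik, Double Affine Hecke Algebras, London Math. Soc. Lecture Note Ser. 319, Cambridge University Press, 2005.

\bibitem{ffjmm} B. Feigin, E. Feigin, M. Jimbo, T. Miwa, E. Mukhin, Quantum continuous $\mathfrak{gl}_\infty$: semi-infinite construction of representations, Kyoto J. Math. 51 (2011) 337--364.

\bibitem{fjmm} B. Feigin, M. Jimbo, T. Miwa, E. Mukhin, Quantum toroidal $\mathfrak{gl}_1$ algebra: plane partitions, Kyoto J. Math. 52 (2012) 621--659.

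\bibitem{ft} B. Feigin, A. Tsymbaliuk, Equivariant $K$-theory of Hilbert schemes via shuffle algebra, Kyoto J. Math. 51 (2011) 831--854.

\bibitem{fm} E. Frenkel, E. Mukhin, Combinatorics of $q$-characters of finite-dimensional representations of quantum affine algebras, Comm. Math. Phys. 216 (2001) 23--57.

\bibitem{ls} W. Lin, Y. Su, Graded modules for Virasoro-like algebra, arXiv:0712.0144.

\bibitem{lt} W. Lin, S. Tan, Nonzero level Harish-Chandra modules over the Virasoro-like algebra, J. Pure Appl. Algebra 204 (2006) 90--105.

\bibitem{mathieu} O. Mathieu, Classification of Harish-Chandra modules over the Virasoro Lie algebra, Invent. Math. 107 (1992) 225--234.

\bibitem{mz} V. Mazorchuk, K. Zhao, Supports of weight modules over Witt algebras, Proc. Roy. Soc. Edinburgh Sect. A 141 (2011) 155--170.

\bibitem{miki} K. Miki, A $(q,\gamma)$ analog of the $W_{1+\infty}$ algebra, J. Math. Phys. 48 (2007) 123520.

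\bibitem{negut} A. Negu\c{t}, Category $\mathcal O$ for quantum loop algebras, Duke Math. J. 175 (2026) 1803--1860.

\bibitem{sv1} O. Schiffmann, E. Vasserot, The elliptic Hall algebra, Cherednik Hecke algebras and Macdonald polynomials, Compos. Math. 147 (2011) 188--234.

\bibitem{sv2} O. Schiffmann, E. Vasserot, The elliptic Hall algebra and the $K$-theory of the Hilbert scheme of $\mathbb A^2$, Duke Math. J. 162 (2013) 279--366; section numbers refer to arXiv:0905.2555.

\bibitem{young} C. Young, Quantum loop algebras and $\ell$-root operators, Transform. Groups 20 (2015) 1195--1226.

\end{thebibliography}

\end{document}
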